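\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unit distances in $\ell_p$ planes]{On the order of growth of the number of unit distances in $\ell_p$ planes}
\author{Claude}
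\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>1$ be a real number, and let $U_p(n)$ be the largest number of unit distances among $n$ points of the plane with the $\ell_p$ norm.
We prove that, for all but countably many $p$,
$$U_p(n)=O(n\log n\log\log n),$$
and that this bound is attained up to a factor $O((\log\log\log\log n)^4)$.
The best previous upper bound, due to Adiprasito and Buci\'c, was of order $n\log^2n$.
Our upper bound comes from a sharp combinatorial theorem: if every $m$-dimensional rational subspace contains $O(m\log m)$ vectors of a set $E$, then $n$ points form $O(n\log n\log\log n)$ pairs with difference in $E$.
Under Schanuel's conjecture, both estimates for $U_p(n)$ also hold for every irrational algebraic $p>1$ and for $p=\pi$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the unit distance problem of Erd\H{o}s \cite{Erdos} in the plane with the norm $(|x|^p+|y|^p)^{1/p}$, where $p>1$.
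The problem is to find the order of growth of $U_p(n)$, the largest number of unordered pairs at distance one among $n$ points.

For a norm that is typical in the sense of Baire category, Matou\v{s}ek \cite{Mat} proved the upper bound $O(n\log n\log\log n)$, and asked for a similar result for most of the $\ell_p$ norms.
The answer for typical norms is now known to be $(1+o(1))n\log_2n$ \cite{ABS,GST}.
For $\ell_p$ norms, Adiprasito and Buci\'c \cite{AB} recently obtained the first near-linear upper bound, together with a lower bound:
\begin{equation}\label{eq:AB}
c\,n\log n\,\frac{\log\log n}{\log\log\log n}\le U_p(n)\le\Big(\frac12+o(1)\Big)n(\log_2n)^2 .
\end{equation}
Here the left inequality holds for every $p>1$, and the right one for all but countably many $p$.
The two sides differ by almost a full logarithm.

In what follows, $\log$ is the natural logarithm, $\log^{(j)}$ is its $j$-th iterate, and $\td$ is the transcendence degree, over $\Q$ unless another field is indicated.
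Our main result improves both sides of (\ref{eq:AB}) for typical $p$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
For all but countably many $p>1$ there is $c_p>0$ such that, for all sufficiently large $n$,
\begin{equation}\label{eq:main}
c_p\,\frac{n\log n\log\log n}{(\log^{(4)}n)^4}\le U_p(n)\le C\,n\log n\log\log n .
\end{equation}
If Schanuel's conjecture is true, then (\ref{eq:main}) also holds for every irrational algebraic $p>1$ and for $p=\pi$.
\end{theorem}

Thus Matou\v{s}ek's bound holds for typical $\ell_p$ norms, and for them it is essentially the truth:
$U_p(n)=n\log n\,(\log\log n)^{1+o(1)}$.
We do not remove the remaining factor $(\log^{(4)}n)^4$.
Only the last sentence of the theorem is conditional; the conjecture is recalled in Section~\ref{sec:main}.

Let $E$ be a set of non-zero vectors in a vector space over $\Q$.
For a finite subset $S$ of this space put
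$$N(S,E):=|\{(z,u)\in S\times E:\ z+u\in S\}|.$$
Given $A\ge1$, we call $E$ \emph{$A$-sparse} if every subspace of dimension $m\ge1$ contains at most $Am(1+\log m)$ elements of $E$.
It was discovered in \cite{AB} that typical $\ell_p$ circles are sparse in this sense.
The method of \cite{ABS} then gives $N(S,E)=O(n\log^2n)$ for $|S|=n$.
The principal new ingredient of this paper is the following replacement for that step.

\begin{theorem}\label{thm:sparse}
For every $A\ge1$ there is a constant $C(A)$ such that, if $E$ is $A$-sparse and $|S|=n\ge3$, then
$$N(S,E)\le C(A)\,n\log n\log\log n .$$
\end{theorem}

Three examples show what can be expected from these statements.

\begin{example}
Some exponents have to be excluded from Theorem~\ref{thm:main}.
By \cite{Sawin}, $U_2(n)>n^{1.014}$ for arbitrarily large $n$.
\end{example}

\begin{example}\label{ex:cube}
Theorem~\ref{thm:sparse} is sharp.
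Take a basis $(e_P)$ indexed by the $2^d$ vertices of the $d$-dimensional cube, and let $E$ contain one vector $e_P-e_Q$ for each edge $PQ$.
The edges whose vectors lie in a given $m$-dimensional subspace cover at most $2m$ vertices.
By the edge-isoperimetric inequality in the cube there are at most $m\log_2(2m)$ of them, so $E$ is $2$-sparse.
Let $S$ consist of all vectors with coordinates $0$ and $1$.
Then $n=2^{2^d}$ and
$$N(S,E)=d\,2^{d-1}\cdot\frac n4=\frac18\,n\log_2n\,\log_2\log_2n .$$
\end{example}

\begin{example}\label{ex:circle}
The $\ell_p$ circle imitates Example~\ref{ex:cube}.
If $t>0$, $\xi'=\xi+t^{-p}$ and $\xi<c<\xi'$, then
\begin{equation}\label{eq:unit}
t\cdot\big((c-\xi)^{1/p},\ (\xi'-c)^{1/p}\big)
\end{equation}
is a unit vector.
Let $t$ range over a set $T$, and let $\xi,\xi'$ range over the subset sums of the numbers $t^{-p}$.
We get one unit vector for each edge of a cube that crosses the level $c$.
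Up to the factor $t$, it is a sum of two vectors attached to the ends of the edge.
This is the mechanism behind the lower bound in \cite{AB}.
The factors $t$ force a larger point set, and our improvement comes from a more economical choice of $T$.
\end{example}

\section{Entropy and sparse sets}\label{sec:prelim}

Here we introduce a weighted version of $N(S,E)$, relate it to entropy, and show that the $\ell_p$ circle is sparse under a transcendence condition on $p$ (Theorem~\ref{thm:circle}).

Let $S$ be a set of $n$ points in a vector space over $\Q$.
Let $\mu$ be a probability measure on $S$, extended by zero outside $S$, and let $Z$ be a random point with law $\mu$.
For a non-zero vector $u$ put
$$\mu_u(z):=\frac{\mu(z)\mu(z+u)}{\mu(z)+\mu(z+u)},\qquad \omega_u(\mu):=\sum_z\mu_u(z),$$
with the convention $0/0=0$.
If $\mu$ is uniform on $S$, then $\sum_{u\in E}\omega_u(\mu)=N(S,E)/(2n)$.
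Since $\mu_u(z)\le\min\{\mu(z),\mu(z+u)\}$, every function $\varphi\ge0$ satisfies
\begin{equation}\label{eq:ends}
\sum_z\mu_u(z)\big(\varphi(z)+\varphi(z+u)\big)\le2\,\Ex\,\varphi(Z).
\end{equation}

For a subspace $F$, denote by $H_F$ the Shannon entropy of the random coset $Z+F$.
Thus $0\le H_F\le H(\mu)\le\log n$, where $H(\mu)$ is the entropy of $Z$.

\begin{definition}
If $u\notin F$, the set of \emph{light points} is
$$L(F,u):=\big\{z\in S:\ \mu(z+F)\le\max\{\mu(z+u+F),\ \mu(z-u+F)\}\big\}.$$
If $u\in F$, we put $L(F,u):=\emptyset$.
\end{definition}

Whether a point $z\in S$ is light depends only on $z+F$.
If $u\notin F$ and $z,z+u\in S$, then at least one of these two points is light.

\begin{lemma}\label{le:light}
We have $H_F-H_{F+\Q u}\ge(\log2)\,\mu(L(F,u))$.
\end{lemma}

\begin{proof}
The left side is the expected logarithm of $\mu(Z+F+\Q u)/\mu(Z+F)$.
This ratio is always at least $1$, and it is at least $2$ when $Z$ is light.
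\end{proof}

We deduce a weighted form of the usual edge bound for subgraphs of a grid (cf.\ \cite[Lemma~4.3]{ABS}).

\begin{corollary}\label{cor:indep}
If $B$ is linearly independent, then $\sum_{u\in B}\omega_u(\mu)\le3\log n$.
In particular, $N(S,B)\le6n\log n$.
\end{corollary}

\begin{proof}
For $u\notin F$, apply (\ref{eq:ends}) to the indicator function of $L(F,u)$.
This gives $\omega_u(\mu)\le2\mu(L(F,u))\le3(H_F-H_{F+\Q u})$.
Adjoin the vectors of $B\cap(S-S)$ to $F=0$ one at a time and add up the inequalities.
\end{proof}

\begin{definition}\label{def:tame}
A real number $p>1$ is \emph{tame} if
$$\td\Q(x_1,\dots,x_r)+\td\Q(x_1^p,\dots,x_r^p)\ge r$$
for all multiplicatively independent positive real numbers $x_1,\dots,x_r$.
\end{definition}

For exponentially transcendental $p$, the next theorem follows from \cite[Theorem~3]{AB}, and the counting argument below is the one used there.
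We include it because tame exponents are allowed to be algebraic.
The valuations that it requires are constructed in the Appendix.

\begin{theorem}\label{thm:circle}
If $p$ is tame, then the circle $\{(x,y)\in\R^2:\ |x|^p+|y|^p=1\}$ is $160$-sparse.
\end{theorem}

\begin{proof}
Let $W\subset\R$ be a $\Q$-subspace of dimension $a\ge1$, and let $\Sigma$ be a finite set of solutions of $x^p+y^p=1$ with positive $x,y\in W$.
We claim that
\begin{equation}\label{eq:count}
|\Sigma|\le2a+12a\log(2a).
\end{equation}
Let $\Lambda$ be the multiplicative group generated by the coordinates of these solutions, and let $v_1,v_2$ be the valuations provided by Theorem~\ref{thm:valuations}.
Put
$$\mathcal M:=\{x^p:\ x\in\Lambda,\ v_1(x)=0\}.$$
Then $v_2$ is injective on the group $\mathcal M$.
Elements with distinct values under a valuation trivial on $\Q$ are linearly independent over $\Q$.
Hence $\mathcal M$ is linearly independent, and $v_1$ takes at most $a$ values on the coordinates.
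Consequently all the numbers $X=x^p$ and $Y=y^p$, for $(x,y)\in\Sigma$, lie in at most $a$ cosets of $\mathcal M$.

Each coset contains at most one element with $v_2=0$, and either of $X,Y$ determines the solution.
So at most $2a$ solutions have $v_2(X)=0$ or $v_2(Y)=0$.
For all other solutions, the equation $X+Y=1$ forces $v_2(X)=v_2(Y)$.

Choose a set $R$ of representatives of the cosets such that any two representatives whose values are congruent modulo $v_2(\mathcal M)$ have equal values.
For one of the remaining solutions write $X=\rho/M$ and $Y=\rho'/M'$, where $\rho,\rho'\in R$ and $M,M'\in\mathcal M$.
Then $v_2(\rho)=v_2(\rho')$, whence $M=M'$ and $\rho+\rho'=M$.
The pair $(-\rho',M)$ determines the solution and is counted by $N(R\cup(-R),\mathcal M)$.
Now (\ref{eq:count}) follows from Corollary~\ref{cor:indep}.

The coordinates of the vectors in an $m$-dimensional $\Q$-subspace of $\R^2$ span a space of dimension $a\le2m$.
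Taking into account the signs and the four points on the axes, we find at most $4+4(4m+24m\log(4m))\le160m(1+\log m)$ unit vectors in this subspace.
\end{proof}

\section{Case of few directions}\label{sec:few}

When few vectors of $E$ are in use, it is enough to select an independent subset greedily, as in \cite[Lemma~4.5]{ABS}.

\begin{lemma}\label{le:few}
Let $D$ be an $A$-sparse set of $k\ge1$ vectors.
Then every probability measure $\mu$ on $S$ satisfies
$$\sum_{u\in D}\omega_u(\mu)\le3A(1+\log k)\log n .$$
\end{lemma}

\begin{proof}
List the vectors as $u_1,\dots,u_k$, with weights $\omega_1\ge\dots\ge\omega_k$, and put $\omega_{k+1}:=0$.
Let $B$ consist of the vectors that are not in the span of their predecessors, and let $r_j:=\dim\spn(u_1,\dots,u_j)$.
Sparsity gives $j\le A(1+\log k)r_j$.
Therefore
$$\sum_{j=1}^k\omega_j=\sum_{j=1}^kj(\omega_j-\omega_{j+1})
\le A(1+\log k)\sum_{j=1}^kr_j(\omega_j-\omega_{j+1}).$$
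The last sum equals $\sum_{u\in B}\omega_u(\mu)$, and Corollary~\ref{cor:indep} applies.
\end{proof}

For $k\le(\log n)^4$ this is the estimate we want.
In general, however, $k$ can be a power of $n$, and then the lemma loses almost a logarithm.

\section{Case of many directions}\label{sec:many}

We reduce the general case to Lemma~\ref{le:few} by showing that an extremal weighted configuration uses few directions.
Passing to a subgraph with good expansion, and adding directions one at a time, are steps that already appear in \cite[Section~2]{Mat}.
Here the expansion takes the form of a logarithmic Sobolev inequality.
We combine it with the corresponding inequality for a random set of directions.

Fix an $A$-sparse set $E$ and a set $S$ of $n$ points, where $n$ is sufficiently large in terms of $A$.
Put $\lambda:=10^4A\log\log n$.
For a probability measure $\mu$ on $S$ and a subset $D\subset E\cap(S-S)$ define
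$$\Psi(\mu,D):=\sum_{u\in D}\omega_u(\mu)-\lambda H(\mu)-\log n\cdot\log\log(|D|+3).$$
By compactness $\Psi$ attains its maximum.
For the rest of this section $(\mu,D)$ is a maximizer, and $k:=|D|$.

\begin{proposition}\label{prop:few}
We have $k\le(\log n)^4$.
\end{proposition}

Assume the contrary and put $g:=\log k$, so that
\begin{equation}\label{eq:g}
4\log\log n<g\le2\log n .
\end{equation}
We first record two consequences of maximality.

\begin{lemma}\label{le:weight}
Every $u\in D$ satisfies $\omega_u(\mu)\ge(\log n)/(2kg)$.
\end{lemma}

\begin{proof}
Deleting $u$ from $D$ does not increase $\Psi$.
It remains to note that, for large $k$,
$$\log\log(k+3)-\log\log(k+2)\ge\frac1{(k+3)\log(k+3)}\ge\frac1{2kg}.\qedhere$$
\end{proof}

For a random variable $h\ge0$ write $\Ent(h):=\Ex(h\log h)-\Ex h\cdot\log\Ex h$.

\begin{lemma}\label{le:lsi}
Every function $f\ge0$ on $S$ satisfies
$$\lambda\Ent\big(f(Z)^2\big)\le2\sum_{w\in D}\sum_z\mu_w(z)\big(f(z)-f(z+w)\big)^2 .$$
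\end{lemma}

\begin{proof}
By continuity we may assume that $f>0$.
For a positive measure $\nu$ with the same support as $\mu$ and with total mass $|\nu|$, define $\omega_w(\nu)$ by the same formula as before, and put
$$\Phi(\nu):=\sum_{w\in D}\omega_w(\nu)-\lambda\sum_z\nu(z)\log\frac{|\nu|}{\nu(z)} .$$
This function is smooth and homogeneous of degree one.
By maximality, $\Phi(\nu)\le\Phi(\mu)|\nu|$, with equality at $\nu=\mu$.
Hence the derivative of $\Phi$ at $\mu$ is the linear form $\nu\mapsto\Phi(\mu)|\nu|$, and
\begin{equation}\label{eq:tangent}
d\Phi_\mu(\nu)-\Phi(\nu)\ge0\quad\text{for all }\nu .
\end{equation}
Take $\nu=f^2\mu$.
The entropy term contributes $-\lambda\Ent(f(Z)^2)$ to the left side of (\ref{eq:tangent}).
Consider now a pair $z,z+w\in\supp\mu$.
Denote the values of $\mu$ at these points by $a,b$, and the values of $f^2$ by $h,h'$.
The contribution of the pair is
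$$\frac{ab(bh+ah')}{(a+b)^2}-\frac{ab\,hh'}{ah+bh'}=\Big(\frac{ab}{a+b}\Big)^2\frac{(h-h')^2}{ah+bh'} .$$
Since $a,b\ge ab/(a+b)=\mu_w(z)$, this is at most
$$\mu_w(z)\frac{(h-h')^2}{h+h'}\le2\mu_w(z)\big(\sqrt h-\sqrt{h'}\big)^2.\qedhere$$
\end{proof}

Give the vectors of $D$ independent exponential arrival times of rate one, independent of $Z$.
Let $T_s\subset D$ be the set of vectors that have arrived by time $s$, and let $F_s:=\spn T_s$.
Then $(T_s)$ is a Markov chain with generator
$$\mathcal Q:=\sum_{w\in D}\nabla_w,\qquad\text{where}\quad\nabla_wf(T):=f(T\cup\{w\})-f(T).$$
Put $t_0:=1/(32Ag)$.

\begin{lemma}\label{le:choice}
There exist $t\in[t_0,2t_0]$ and $u\in D$ such that
$$\Prob(u\notin F_t)\ge\frac12\qquad\text{and}\qquad\Prob\big(Z\in L(F_t,u)\big)\le\frac{256Ag\log n}k .$$
\end{lemma}

\begin{proof}
By Lemma~\ref{le:light},
$$-\frac d{ds}\,\Ex H_{F_s}=\sum_{w\in D}\Ex\big(H_{F_s}-H_{F_s+\Q w}\big)\ge\frac12\sum_{w\in D}\Prob\big(Z\in L(F_s,w)\big).$$
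The entropy stays between $0$ and $\log n$.
So for some $t\in[t_0,2t_0]$ the last sum is at most $(2\log n)/t_0=64Ag\log n$.
For this $t$, at most $k/4$ vectors violate the second inequality of the lemma.

By sparsity, $|D\cap F_t|\le A(1+g)|T_t|\le2Ag|T_t|$.
Since $\Ex|T_t|\le2t_0k$, we get $\sum_{w\in D}\Prob(w\in F_t)\le k/8$.
Hence at most $k/4$ vectors violate the first inequality.
\end{proof}

We shall need three standard facts about $\Ent$.
The first is subadditivity \cite[Theorem~4.10]{BLM}: for a non-negative function $h$ of two independent variables $Z$ and $T$,
\begin{equation}\label{eq:subadd}
\Ent(h)\le\Ex\Ent_Z(h)+\Ex\Ent_T(h),
\end{equation}
where the subscript shows the variable being averaged.
The second is the logarithmic Sobolev inequality for biased product measures (\cite{DSC}; see also \cite[Theorem~5.2]{BLM}).
If $T$ contains each element of $D$ independently with probability $q\in(0,1/4]$, then
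\begin{equation}\label{eq:biased}
\Ent\big(f(T)^2\big)\le\frac{q}{1-2q}\log\Big(\frac{1-q}q\Big)\sum_{w\in D}\Ex(\nabla_wf)^2\le2\sqrt q\sum_{w\in D}\Ex(\nabla_wf)^2 .
\end{equation}
(In the usual formulation the summands are the expected variances in single coordinates, which equal $q\,\Ex(\nabla_wf)^2$.)
The third is a consequence of Jensen's inequality \cite[Lemma~2.3]{FS}: for $f\ge0$ with $\Ex f>0$,
\begin{equation}\label{eq:jensen}
\Ent(f^2)\ge\Ex f^2\cdot\log\frac{\Ex f^2}{(\Ex f)^2} .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
Take $t$ and $u$ from Lemma~\ref{le:choice}, and put $a:=\Prob(Z\in L(F_t,u))$.
For $0\le s\le t$, $z\in S$ and $T\subset D$ define
$$G_s(z,T):=\Prob\big(z\in L(\spn(T\cup T_{t-s}),u)\big),\qquad b(s):=\Ex\,G_s(Z,T_s)^2 .$$
Thus $G_s=e^{(t-s)\mathcal Q}G_t$, and $\Ex\,G_s(Z,T_s)=a$ for all $s$.
Since $\partial_sG_s=-\mathcal QG_s$, we have
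\begin{equation}\label{eq:derivative}
b'(s)=\Ex\big(\mathcal Q(G_s^2)-2G_s\mathcal QG_s\big)=\sum_{w\in D}\Ex(\nabla_wG_s)^2\ge0,
\end{equation}
where all functions are evaluated at $(Z,T_s)$.
We shall show that $b$ grows only slightly on $[0,t]$, while the two logarithmic Sobolev inequalities force it to grow fast.

The function $G_t$ is an indicator, so $b(t)=a$.
If $z,z+u\in S$, then one of these points is light whenever $u\notin F_t$.
Hence $G_0(z,\emptyset)+G_0(z+u,\emptyset)\ge1/2$, and the sum of the squares of these two numbers is at least $1/8$.
By (\ref{eq:ends}) and Lemma~\ref{le:weight},
$$b(0)\ge\frac{\omega_u(\mu)}{16}\ge\frac{\log n}{32kg} .$$
Comparing this with the bound on $a$ in Lemma~\ref{le:choice}, we obtain
\begin{equation}\label{eq:ratios}
\frac{b(t)}{b(0)}\le2^{13}Ag^2\le g^3,\qquad\frac{b(0)}{a^2}\ge\frac k{2^{21}A^2g^3\log n}\ge e^{g/2}.
\end{equation}
Here we used (\ref{eq:g}) and the assumption that $n$ is large.
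Since $b(s)\ge b(0)$, inequality (\ref{eq:jensen}) gives
\begin{equation}\label{eq:lowerent}
\Ent\big(G_s(Z,T_s)^2\big)\ge\frac g2\,b(s).
\end{equation}

Now we bound the same entropy from above.
Let $w\in D$ and $z,z+w\in S$.
Lightness depends only on the coset, so $G_s(z,T\cup\{w\})=G_s(z+w,T\cup\{w\})$.
Consequently
$$\big(G_s(z,T)-G_s(z+w,T)\big)^2\le2\big(\nabla_wG_s(z,T)\big)^2+2\big(\nabla_wG_s(z+w,T)\big)^2 .$$
Apply Lemma~\ref{le:lsi} to $G_s(\cdot,T)$, use (\ref{eq:ends}), and average over $T=T_s$.
In view of (\ref{eq:derivative}), the result is
$$\Ex\Ent_Z(G_s^2)\le\frac8\lambda\,b'(s).$$
The set $T_s$ contains each vector independently with probability $1-e^{-s}\le t\le1/16$.
Therefore (\ref{eq:biased}) gives $\Ex\Ent_T(G_s^2)\le2\sqrt t\,b'(s)$.
Together with (\ref{eq:subadd}) and (\ref{eq:lowerent}), these two estimates show that
$$\frac g2\le\Big(\frac8\lambda+2\sqrt t\Big)\frac{b'(s)}{b(s)}\qquad(0<s<t).$$
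Integrate over $s$, and use (\ref{eq:ratios}) and $t_0\le t\le2t_0\le1/(16g)$:
$$\frac1{64A}\le\frac{gt}2\le\frac{24\log g}\lambda+\frac{3\log g}{2\sqrt g} .$$
By (\ref{eq:g}), $\log g\le2\log\log n$, so the first term on the right is less than $1/(200A)$.
The second term tends to $0$ as $n\to\infty$, again by (\ref{eq:g}).
For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Since $N(S,E)\le n^2$, we may assume that $n$ is large.
By Proposition~\ref{prop:few} and Lemma~\ref{le:few},
$$\max\Psi\le3A(1+4\log\log n)\log n .$$
Evaluating $\Psi$ at the uniform measure and the whole set $E\cap(S-S)$, we get
$$\frac{N(S,E)}{2n}\le\big(3A(1+4\log\log n)+\lambda+\log\log(n^2+3)\big)\log n.\qedhere$$
\end{proof}

\section{Sets with many unit distances}\label{sec:lower}

We turn Example~\ref{ex:circle} into a general lower bound, and then choose the set $T$.
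For a finitely supported probability measure $\nu$ on a vector space, define the \emph{overlap}
$$o(\nu,u):=\sum_z\min\{\nu(z),\nu(z+u)\}.$$
Overlaps do not decrease when $\nu$ and $u$ are pushed forward by a linear map, and
$$o\big(\nu\otimes\nu',(u,u')\big)\ge o(\nu,u)\,o(\nu',u').$$
The uniform measure on $\{0,\dots,L-1\}$ has overlap $1-j/L$ at every integer $j\in[0,L]$.

\begin{lemma}\label{le:level}
If $E$ is finite and $\sum_{u\in E}o(\nu,u)\ge d$, then some non-empty set $X\subset\supp\nu$ satisfies $N(X,E)\ge d|X|$.
\end{lemma}

\begin{proof}
For $X_\theta:=\{z:\nu(z)>\theta\}$ we have $\int_0^\infty|X_\theta|\,d\theta=1$ and $\int_0^\infty N(X_\theta,E)\,d\theta=\sum_{u\in E}o(\nu,u)$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $p>1$, and let $T$ be a non-empty finite set of positive numbers with $(\max T/\min T)^p\le\kappa$.
Let $\alpha,\beta$ be probability measures on $\R$, supported on at most $N_1\ge2$ and $N_2$ points respectively, such that
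$$o(\alpha,t)\ge\frac12,\qquad o(\beta,t^{-p})\ge\frac12\qquad\text{for all }t\in T.$$
If $\log n\ge2N_2\log N_1$, then
$$U_p(n)\ge\frac{|T|}{64\kappa\log N_1}\,n\log n .$$
\end{proposition}

\begin{proof}
By Lemma~\ref{le:level}, there is a non-empty set $X\subset\R$ with $|X|\le N_2$ that contains at least $|T||X|/2$ pairs $(\xi,\xi')$ of the form $\xi'=\xi+t^{-p}$, $t\in T$.
Let $\sigma:=\max_{t\in T}t^{-p}$.
For $c\in\R$ put $V_c:=\{\xi\in X:|\xi-c|<\sigma\}$, and let $P_c$ be the set of the above pairs with $\xi<c<\xi'$.
Both ends of such a pair belong to $V_c$.
We have
$$\int|V_c|\,dc=2\sigma|X|,\qquad\int|P_c|\,dc\ge\frac{\sigma|T||X|}{2\kappa} .$$
Hence the numbers $c$ with $V_c\ne\emptyset$ and $|P_c|\ge|T||V_c|/(4\kappa)$ form a set of positive measure.

Each pair in $P_c$ gives a unit vector (\ref{eq:unit}).
The $p$-th power of its first coordinate is $t^p(c-\xi)$, and different pairs give different non-constant affine functions of $c$.
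So we can choose $c_1,c_2,\dots$ in this set successively, avoiding finitely many values at each step, so that all the resulting unit vectors are distinct.

Let $J$ be maximal such that the disjoint union $V$ of $V_{c_1},\dots,V_{c_J}$ has at most $\log n/\log N_1$ elements.
As $|V_c|\le N_2$, we have $|V|\ge\log n/(2\log N_1)$.
Let $E$ be the set of unit vectors given by $P_{c_1},\dots,P_{c_J}$.
Then $|E|\ge|T||V|/(4\kappa)$.

Consider the linear map $\R^V\to\R^2$ that sends the basis vector corresponding to $\xi\in V_{c_j}$ to $((c_j-\xi)^{1/p},0)$ if $\xi\le c_j$, and to $(0,(\xi-c_j)^{1/p})$ otherwise.
Let $\nu$ be the image of $\alpha^{\otimes V}$.
Its support has at most $N_1^{|V|}\le n$ points.
Every $u\in E$ is the image of a vector with two coordinates equal to some $t\in T$ and all the others zero, so $o(\nu,u)\ge1/4$.

By Lemma~\ref{le:level}, there is a non-empty set $Y\subset\R^2$ with $|Y|\le n$ and $N(Y,E)\ge|E||Y|/4$.
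Since $E$ lies in the open first quadrant, $Y$ spans at least $N(Y,E)$ unit distances.
Taking $\lfloor n/|Y|\rfloor$ disjoint translates of $Y$, we obtain $U_p(n)\ge|E|n/8$, which is the required bound.
\end{proof}

An arithmetic progression $T$ gives $|T|/\log N_1$ of order $|T|/\log|T|$, and leads to the order of the lower bound in (\ref{eq:AB}).
We do better with a product of two sets.
The first consists of monomials whose $p$-th powers are rational, which keeps $N_2$ small.
The second consists of polynomials in the same monomials, which keeps $N_1$ small.

\begin{lemma}\label{le:T}
Let $p$ be tame, let $s$ be a sufficiently large integer, and let $1\le m\le2^{2^s-2}$ be an integer.
Then there are $T,\alpha,\beta$ as in Proposition~\ref{prop:transfer}, with $\kappa=(2e^2)^p$ and
$$|T|=ms^s,\qquad\log N_1\le3s^{s+1},\qquad\log N_2\le5ms^2\log s .$$
\end{lemma}

\begin{proof}
Divide $[s^4,2s^4]$ into $s^2$ intervals of equal length.
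By the prime number theorem, one of them contains $s+1$ primes $q_0<q_1<\dots<q_s$.
Then $q_s/q_0\le1+s^{-2}$.
Put $\gamma_i:=(q_0/q_i)^{1/p}$ for $1\le i\le s$.
These numbers are multiplicatively independent and have rational $p$-th powers.
As $p$ is tame, they are algebraically independent.
For $a\in\{0,\dots,s\}^s$, the monomial $\gamma^a:=\prod\gamma_i^{a_i}$ satisfies $1\le(\gamma^a)^{-p}\le e$, and so $1/e\le\gamma^a\le1$.

Consider the multilinear polynomials in $s$ variables with coefficients in $\{0,1\}$, with constant term $1$ and with at least $2^{s-1}$ terms.
There are at least $2^{2^s-2}$ of them.
Choose a family $\mathcal F$ of $m$ such polynomials, and put
$$T:=\big\{\gamma^af(\gamma):\ a\in\{0,\dots,s-1\}^s,\ f\in\mathcal F\big\}.$$
By algebraic independence and the condition on the constant term, an element of $T$ determines $a$ and $f$.
Thus $|T|=ms^s$.
Also $T\subset[2^{s-1}e^{-2},2^s]$, which gives the stated value of $\kappa$.

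Let $\alpha$ be the law of $\sum_bn_b\gamma^b$, where $b$ runs over $\{0,\dots,s\}^s$ and the $n_b$ are independent and uniform on $\{0,\dots,2^{s+1}-1\}$.
Adding $t\in T$ increases at most $2^s$ of the coefficients by one, so
$$o(\alpha,t)\ge(1-2^{-s-1})^{2^s}\ge\frac12 .$$
We can take $\log N_1=(s+1)^{s+1}\log2\le3s^{s+1}$.

Put $Q:=q_0^{s^2}$.
Let $\beta$ be the law of $Q^{-1}\sum_{f\in\mathcal F}n_ff(\gamma)^{-p}$, where the $n_f$ are independent and uniform on $\{0,\dots,6Q-1\}$.
For $t=\gamma^af(\gamma)$, adding $t^{-p}$ increases the single coefficient $n_f$ by the integer $Q(\gamma^a)^{-p}\le3Q$.
Hence $o(\beta,t^{-p})\ge1/2$.
We can take $\log N_2=m\log(6Q)\le5ms^2\log s$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Schanuel's conjecture \cite{Lang} asserts the following.
\medskip

{\em If complex numbers $z_1,\dots,z_r$ are linearly independent over $\Q$, then
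$$\td\Q(z_1,\dots,z_r,e^{z_1},\dots,e^{z_r})\ge r.$$}

A proof was announced by OpenAI in December 2026.
We have not checked it, and we treat the conjecture as a hypothesis.
It is used only in the second part of the next lemma.

\begin{lemma}\label{le:tame}
All but countably many $p>1$ are tame.
Under Schanuel's conjecture, every irrational algebraic $p>1$ is tame, and so is $\pi$.
\end{lemma}

\begin{proof}
Bays, Kirby and Wilkie \cite[Theorem~1.1]{BKW} proved the following.
If $p$ is exponentially transcendental, which is the case for all but countably many real $p$, and $x_1,\dots,x_r>0$ are multiplicatively independent, then $x_1,\dots,x_r,x_1^p,\dots,x_r^p$ generate a field of transcendence degree at least $r$ over $\Q(p)$.
This implies the first assertion.

For the second assertion, let $M\subset\R$ be a finite-dimensional $\Q$-subspace.
Denote by $\tau(M)$ the transcendence degree of the field generated by $e^M$, and by $d(M)$ the dimension over $\Q(p)$ of the $\Q(p)$-span of $M$.
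Then $\td\Q(p,M)\le d(M)+\td\Q(p)$.
Apply the conjecture to a basis of $M$, adjoining $i\pi$ in the case $p=\pi$.
In both cases we get
$$\tau(M)\ge\dim M-d(M).$$
Let $L$ be the $\Q$-span of $\log x_1,\dots,\log x_r$, where the $x_i$ are multiplicatively independent.
By submodularity of the transcendence degree,
$$\tau(L)+\tau(pL)\ge\tau(L+pL)+\tau(L\cap pL)\ge2r-d(L)-d(L\cap pL).$$
Choose $\Q(p)$-independent elements $y_1,\dots,y_j\in L\cap pL$ with $j=d(L\cap pL)$, and extend them to a $\Q(p)$-independent system $y_1,\dots,y_{d(L)}$ in $L$.
The numbers $y_1,\dots,y_{d(L)},y_1/p,\dots,y_j/p$ lie in $L$.
They are linearly independent over $\Q$ because $p$ is irrational.
Hence $d(L)+d(L\cap pL)\le r$, and $\tau(L)+\tau(pL)\ge r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{le:tame}, it suffices to prove (\ref{eq:main}) for tame $p$.
The upper bound follows from Theorems~\ref{thm:circle} and~\ref{thm:sparse}.

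For the lower bound put
$$s:=\lceil2\log^{(4)}n\rceil,\qquad m:=\Big\lfloor\frac{\log\log n}{10s^2\log s}\Big\rfloor .$$
Since $2^s\ge(\log^{(3)}n)^{4/3}$, we have $1\le m\le\log\log n\le2^{2^s-2}$ for large $n$.
So Lemma~\ref{le:T} applies, and gives $N_2\le\sqrt{\log n}$ and $\log N_1\le3s^{s+1}\le\log\log n$.
In particular $2N_2\log N_1\le\log n$.
By Proposition~\ref{prop:transfer},
$$U_p(n)\ge\frac m{192\kappa s}\,n\log n\ge\frac{n\log n\log\log n}{4000\,\kappa\,s^3\log s}$$
for large $n$, and the theorem follows.
\end{proof}

\section{Open questions}

1.\quad
Is $U_p(n)=o(n\log n\log\log n)$ for tame $p$?
By Example~\ref{ex:cube}, a positive answer would have to use more about the $\ell_p$ circle than its sparsity.
\medskip

2.\quad
Does (\ref{eq:main}) hold for every irrational $p>1$, with both constants depending on $p$?
Tameness cannot settle this.
For $p=\log3/\log2$, the inequality in Definition~\ref{def:tame} fails already for the single number $x_1=2$.
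\medskip

3.\quad
What is the order of $U_p(n)$ for rational $p\ne2$, for instance for $p=3$ or $p=4$?

\section{Appendix}

Here we construct the valuations used in Theorem~\ref{thm:circle}.
For exponentially transcendental $p$, a statement of this kind is \cite[Proposition~12]{AB}.
Our proof assumes only tameness and follows the differential method of Ax \cite{Ax}.
It relies on the following fact \cite[Proposition~4]{Ros}, in which $\Omega_{K/C}$ is the space of K\"ahler differentials.

\begin{proposition}\label{prop:ros}
Let $C\subset K$ be fields of characteristic zero.
Let $c_1,\dots,c_l\in C$ be linearly independent over $\Q$, and let $f_1,\dots,f_l\in K^\times$.
If $\sum_jc_j\,df_j/f_j=0$ in $\Omega_{K/C}$, then all the $f_j$ are algebraic over $C$.
\end{proposition}

\begin{theorem}\label{thm:valuations}
Let $p$ be tame, and let $\Lambda$ be a finitely generated multiplicative group of positive real numbers.
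Then there are real valuations $v_1$ of $\Q(\Lambda)$ and $v_2$ of $\Q(\Lambda^p)$, both trivial on $\Q$, such that the only $x\in\Lambda$ with $v_1(x)=v_2(x^p)=0$ is $x=1$.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_r$ be a basis of $\Lambda$.
Choose embeddings $\iota_1:\Q(\Lambda)\to\C$ and $\iota_2:\Q(\Lambda^p)\to\C$, and a number $y\in\C$, so that transcendence bases of the two images, together with $y$, are algebraically independent.
Put
$$\xi_i:=\iota_1(x_i),\qquad\eta_i:=\iota_2(x_i^p),\qquad k:=\Q(y),\qquad K:=k(\xi,\eta).$$
By tameness and the choice of the embeddings, every subspace $M\subset\Q^r$ satisfies
\begin{equation}\label{eq:free}
\td_kk\big(\xi^\alpha,\eta^\beta:\ \alpha,\beta\in M\cap\Z^r\big)\ge\dim M .
\end{equation}

{\bf Claim.}\quad
The forms $\theta_i:=d\eta_i/\eta_i-y\,d\xi_i/\xi_i$, $1\le i\le r$, are linearly independent in $\Omega_{K/k}$.

We first deduce the theorem from the claim.
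The space $\Omega_{K/k}$ is the direct sum of the span of the $d\xi_i$ and the span of the $d\eta_i$.
Multiplication of the first summand by $-y$ takes $d\zeta_i/\zeta_i$ to $\theta_i$, where $\zeta_i:=\xi_i\eta_i$.
Hence the $d\zeta_i$ are linearly independent, and the $\zeta_i$ are algebraically independent.
Complete them to a transcendence basis of $K$ over $\Q$.
Take a monomial valuation, trivial on $\Q$, that gives the elements of this basis $\Q$-independent real values, and extend it to a valuation $v$ of $K$.
Put $v_j:=v\circ\iota_j$.
If $x=\prod x_i^{\alpha_i}$ and $v_1(x)=v_2(x^p)=0$, then $v(\zeta^\alpha)=0$, so $\alpha=0$.

It remains to prove the claim.
Let $\Theta$ be the span of the $\theta_i$.
Let $\Delta$ be the space of $k$-derivations of $K$ that annihilate $\Theta$, and let $C\subset K$ be the field of their common constants.
This field is algebraically closed in $K$.
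By duality, $dC\subset\Theta$.
The span of $dC$ has dimension $\td_kC$, and the quotient of $\Omega_{K/k}$ by this span is $\Omega_{K/C}$.
Let $R\subset K^r$ be the space of linear relations among the images $\bar\theta_i$ of the $\theta_i$ in $\Omega_{K/C}$, and let $\rho:=\dim R$.
Then
$$\dim\Theta=\td_kC+r-\rho ,$$
so we have to show that $\td_kC\ge\rho$.

Each $\partial\in\Delta$ acts on $\Omega_{K/C}$ by the Lie derivative $f\,dh\mapsto(\partial f)\,dh+f\,d(\partial h)$, which sends $\bar\theta_i$ to $d(\theta_i(\partial))=0$.
Therefore $R$ is stable under the coordinatewise action of $\Delta$.
It follows that the reduced echelon basis of $R$ lies in $C^r$.

Let $L\subset\Q^{2r}$ be the span of the integer vectors $(\alpha,\beta)$ with $\xi^\alpha\eta^\beta\in C$.
For $\tau\in R\cap C^r$ write $(-y\tau,\tau)=\sum_jc_j(\alpha_j,\beta_j)$, with integer vectors $(\alpha_j,\beta_j)$ and with $c_j\in C$ linearly independent over $\Q$.
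Proposition~\ref{prop:ros} shows that all the $(\alpha_j,\beta_j)$ belong to $L$.
Thus $(-y\tau,\tau)\in L\otimes C$.
This condition on $\tau$ is a linear system with coefficients in $k$, so
$$R':=\{\tau\in k^r:\ (-y\tau,\tau)\in L\otimes k\}$$
has dimension at least $\rho$ over $k$.

Consider the non-zero polynomial vectors $\tau=\sum_{j=0}^dy^je_j$ in $R'$, where $e_j\in\Q^r$ and $e_d\ne0$.
Let $M$ be the $\Q$-span of all their coefficients, and let $M_0\subset M$ be the span of their leading coefficients.
Any projection $\Q^r\to M_0$, extended $k$-linearly, is injective on $R'$.
Hence $\dim M_0\ge\rho$.
Since $y$ is transcendental, for each such $\tau$ the vectors
$$(0,e_0),\ (-e_0,e_1),\ \dots,\ (-e_{d-1},e_d),\ (-e_d,0)$$
belong to $L$.
So the second projection maps $L':=L\cap(M\times M)$ onto $M$, and its kernel contains $M_0\times\{0\}$.
This gives $\dim L'\ge\dim M+\rho$.

The monomials $\xi^\alpha\eta^\beta$ with integer exponents in $L'$ lie in $C$.
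Therefore the left side of (\ref{eq:free}) is at most
$$\td_kC+2\dim M-\dim L'\le\td_kC+\dim M-\rho .$$
By (\ref{eq:free}), $\td_kC\ge\rho$, as required.
\end{proof}

\end{document}
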